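\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[subsection]{Remark}

\newcommand{\mC}{\mathbb{C}}
\newcommand{\mR}{\mathbb{R}}
\newcommand{\mZ}{\mathbb{Z}}
\newcommand{\mS}{\mathbb{S}}
\newcommand{\mT}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\eps}{\varepsilon}
\newcommand{\KL}{\unlhd}
\newcommand{\op}{\mathrm{op}}
\newcommand{\Lot}{\otimes^{\mathbf{L}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
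\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\CC}{CC}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\GK}{GKdim}

\title[The primitive spectrum of symplectic resolutions]{The primitive spectrum of quantised symplectic resolutions and rational Cherednik algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine all inclusions between primitive ideals for two families of algebras. The first consists of the quantisations, satisfying abelian localisation, of conical symplectic resolutions with isolated torus fixed points. The second consists of the rational Cherednik algebras of all complex reflection groups, at all parameters. The answer is a closed formula in the decomposition numbers of category~$\cO$. A certain orthogonal projection of the class of a simple module $L$ is a non-negative combination of classes of simple modules, and $L'$ occurs in it precisely when $\Ann L\subset\Ann L'$. This extends the theorems of Joseph and Vogan for semisimple Lie algebras, by a proof which uses neither projective functors nor twisting functors.
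\end{abstract}

\maketitle

\section{Introduction}

\subsection{} The primitive spectrum of an algebra is the set of annihilators of its simple modules, ordered by inclusion. For the infinite dimensional algebras of representation theory it is the usual substitute for a classification of the simple modules. Many of these algebras have a category $\cO$ of highest weight modules, and much is known about the characters of its simple objects. We ask whether those characters determine the primitive spectrum, and if so by what rule.

\subsection{} For a semisimple {\em Lie algebra} the answer is classical. By Duflo's theorem \cite{Du}, every primitive ideal annihilates a simple highest weight module. Joseph \cite{Jo} showed that equality of two annihilators is detected by the leading terms of the characters, the Goldie rank polynomials. Vogan \cite{Vo} described the inclusions, which are given by the left order of Kazhdan and Lusztig \cite{KL}. For basic classical {\em Lie superalgebras}, Musson \cite{Mu} established Duflo's theorem and Coulembier \cite{Co} determined the inclusions. They are generated by the relation that $L'$ is a subquotient of $T_sL$, for a twisting functor $T_s$. These descriptions rest on tensor products with finite dimensional modules and on the Weyl group.

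\subsection{} Category $\cO$ also exists where these tools do not. It was defined for {\em rational Cherednik algebras} in \cite{GGOR}. Ginzburg proved Duflo's theorem for them and posed the classification of their primitive ideals in \cite[Problem~1.2.1]{Gi}. Losev \cite{Lo1} related those ideals to finite dimensional modules for parabolic subgroups, and found all ideals for the symmetric groups.

Braden, Licata, Proudfoot and Webster \cite{BPW,BLPW} developed category $\cO$ for quantised {\em conical symplectic resolutions}. Here the Lie algebra case is the cotangent bundle of the flag variety. Other examples are hypertoric varieties, quiver varieties of finite and affine type $A$, and resolved slices in affine Grassmannians. In this generality, inclusion of annihilators serves in \cite{BLPW} as the definition of the left order. It has been computed for particular families, such as hypertoric varieties \cite{MVdB,BLPW0} and Gieseker spaces \cite{Lo5}. As far as we know, no general description was available.

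\subsection{} We give such a description. Let $M$ be a conical symplectic resolution of dimension $2n$, with a Hamiltonian action of $\mT=\mC^\times$ which has finitely many fixed points. Fix a quantisation for which abelian localisation holds. The characteristic cycles $\CC(L)$ of the simple modules in $\cO$ form a basis of $H^{2n}_\mT(M;\mR)$. This space has a positive definite intersection form. With $\eps$ the equivariant parameter, it also has the flag
$$\eps^nH^0_\mT(M)\;\subset\;\eps^{n-1}H^2_\mT(M)\;\subset\;\cdots\;\subset\;H^{2n}_\mT(M).$$
Project $\CC(L)$ orthogonally onto the first member of the flag to which it is not orthogonal, and write the result as $\sum_{L'}\kappa(L,L')\CC(L')$. Theorem~\ref{thmGeo} states that all $\kappa(L,L')$ are non-negative and that
\begin{equation}\label{eqIntro}
\Ann L\subset\Ann L'\quad\Longleftrightarrow\quad\kappa(L,L')>0 .
\end{equation}
No transitive closure is needed, and $L$ and $L'$ may lie in different blocks. Every primitive ideal has the form $\Ann L$, so this describes the whole primitive spectrum.

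For the rational Cherednik algebra of a complex reflection group $W\subset GL(\fh)$ the rule is more elementary. Expanding $L$ in standard modules gives a virtual character $x$ of $W$. Among the elements $w$ with $x(w)\ne0$, keep those for which $\dim\fh^w$ is maximal, and replace all other values of $x$ by zero. Expand the resulting virtual module in simple modules. By Theorem~\ref{thmCher}, its coefficients are non-negative and satisfy \eqref{eqIntro}.

In both cases the only representation theoretic input is the decomposition matrix. This matrix is given by parabolic Kazhdan--Lusztig polynomials or canonical bases for the groups $G(\ell,1,n)$, see \cite{RSVV}, and for integral quantisations of quiver varieties of finite and affine type $A$, see \cite{We}.

\subsection{} Both results come from one algebraic statement, Theorem~\ref{thmMain}, whose proof has two ingredients. The first is that projective objects of $\cO$ have no higher $\Tor$ with Harish-Chandra bimodules. For Cherednik algebras this is due to Losev \cite[Section~3]{Lo4}. Our general proof uses the Artin--Rees property, in the spirit of \cite{Gi}. The second is that asymptotic ratios of characters are Goldie ranks. For this we adapt the proof, by Jaikin-Zapirain and L\'opez-\'Alvarez \cite[Section~4]{JL}, that a simple noetherian ring has only one Sylvester rank function. That proof goes back to an argument of Stafford. The relation between asymptotics of characters and equivariant multiplicities, which enters Section~\ref{secGeo}, is classical for Lie algebras and is studied for filtered quantisations in \cite{LL}.

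\subsection{} Section~\ref{secPrel} introduces our class of algebras and its Kazhdan--Lusztig order. The two ingredients are established in Sections~\ref{secHC} and~\ref{secGoldie}, and are combined in Section~\ref{secMain}. Sections~\ref{secGeo} and~\ref{secCher} treat symplectic resolutions and Cherednik algebras.

\subsection{} Our method requires finite global dimension. It therefore does not cover all singular quantisations of a symplectic resolution, nor the atypical central characters of Lie superalgebras treated in \cite{Co}. For Cherednik algebras there is no restriction on the parameter.

\section{Preliminaries}\label{secPrel}

Algebras are over $\mC$, and modules are left modules unless stated otherwise. All limits are taken as the real variable $\eps$ decreases to $0$.

\subsection{}\label{secA} Let $A$ be an algebra with an exhaustive filtration $A^{(0)}\subset A^{(1)}\subset\cdots$ by finite dimensional subspaces. Let $h\in A$ be such that $\mathrm{ad}\,h$ preserves the filtration and is diagonalisable with integer eigenvalues. We write $A=\bigoplus_kA_k$ for the eigenspace decomposition. The words {\em graded} and {\em degree} refer to this grading. We assume the following.
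\begin{enumerate}
\item[(A1)] The algebra $\gr A$ is a finite module over a finitely generated central subalgebra $Z$, which is homogeneous for both gradings. The ideal of $Z$ generated by all $Z_k$ with $k\neq0$ has finite codimension.
\end{enumerate}
Then $A$ is noetherian. The algebra $(\gr A)_{\ge0}$ is the degree zero part of $(\gr A)[u]$, with $u$ of degree $-1$. By Hilbert's theorem on invariants, $Z_{\ge0}$ is thus finitely generated and $(\gr A)_{\ge0}$ is finite over it. The same holds in non-positive degrees. Hence $A_{\ge0}$, $A_{\le0}$ and
$$S:=A_{\le0}\otimes(A_{\ge0})^{\op}$$
are noetherian.

\subsection{} For a module $N$, let $N^\mu$ be the generalised eigenspace of $h$ with eigenvalue $\mu$. Category $\cO$ consists of the finitely generated modules $N=\bigoplus_\mu N^\mu$ for which the real parts of the weights $\mu$ are bounded above. Such a module can be graded by placing $N^\mu$ in degree $\lfloor\mathrm{Re}\,\mu\rfloor$. We write $d(N)$ for its Gelfand--Kirillov dimension and set
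$$\ch N=\sum_\mu\dim N^\mu\,e^{\mu\eps}.$$

\begin{lemma}\label{lemGrowth}
Let $N\neq0$ be a finitely generated graded module whose degrees are bounded above. Then each $N_k$ is finite dimensional and $N\in\cO$. For $d=d(N)$, the functions $\eps^d\ch N$ and $\eps^d\sum_k\dim N_k\,e^{k\eps}$ have the same limit $m(N)$, which is finite and positive.
\end{lemma}
\begin{proof}
Choose a good filtration on $N$ by graded subspaces, and bihomogeneous generators of $Z$. The generators of positive degree act nilpotently on $\gr N$. So $\gr N/Z_{<0}\gr N$ is finite dimensional by (A1). By the graded Nakayama lemma, $\gr N$ is finite over the subalgebra generated by the generators of negative degree. Its Hilbert series is therefore rational, with a pole at $1$ of order $d$ and with positive leading coefficient.

The operator which acts on $N_k$ as $h-k$ is a locally finite endomorphism of the finitely generated module $N$. So $N$ is a finite direct sum of graded submodules, on each of which weight and degree differ by a constant. This gives the remaining claims.
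\end{proof}

On modules $N\in\cO$ with $d(N)\le d$ we set $m_d(N)=\lim\eps^d\ch N$. This function is additive and non-negative. It is positive exactly when $N\ne0$ and $d(N)=d$.

\subsection{}\label{secAx} Set $K=K_0(\cO)\otimes\mR$. We make two more assumptions.
\begin{enumerate}
\item[(A2)] The algebra $A$ has finite global dimension. Category $\cO$ is equivalent to the category of finite dimensional modules over a finite dimensional algebra, and $\Ext^\bullet_\cO=\Ext^\bullet_A$ on $\cO$. The Euler form $\chi(N,N')=\sum_i(-1)^i\dim\Ext^i_A(N,N')$ satisfies $\chi(x,x)>0$ for all non-zero $x\in K$.
\item[(A3)] We have $\GK A/\Ann L=2d(L)$ for every simple $L\in\cO$.
\end{enumerate}
From now on $L$ and $L'$ denote simple objects of $\cO$, and $E(L)$ is the injective hull of $L$ in $\cO$. A proper quotient of a prime noetherian algebra of finite Gelfand--Kirillov dimension has smaller dimension. So (A3) gives
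\begin{equation}\label{eqStrict}
\Ann L\subsetneq\Ann L'\ \Rightarrow\ d(L')<d(L),\qquad \Ann L=\Ann L'\ \Rightarrow\ d(L')=d(L).
\end{equation}

\subsection{}\label{secDual} The pair $(A^{\op},h)$ also satisfies (A1), with $(A^{\op})_k=A_{-k}$. The functor $N\mapsto N^*=\bigoplus_\mu(N^\mu)^*$ is an anti-equivalence from $\cO$ to category $\cO$ for $A^{\op}$. Indeed, it reverses submodule lattices, so we need only see that the dual $N$ of an object of the latter category has finite length. Every finitely generated submodule of $N$ lies in $\cO$. Its length is at most $\sum_L\dim N^{\mu_L}$, where $\mu_L$ is a chosen weight of $L$, and this bound proves the claim.

Let $U$ be a finitely generated graded module and let $N\in\cO$ be graded. A graded free resolution of $U$ shows that
\begin{equation}\label{eqDual}
\Ext^i_A(U,N)\ \text{ is the graded dual of }\ \Tor_i^A(N^*,U).
\end{equation}
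Applying this on both sides gives $\Ext^i_A(N',N)\cong\Ext^i_{A^{\op}}(N^*,N'^*)$ for $N,N'\in\cO$. Thus $A^{\op}$ satisfies (A2).

For an ideal $I$, the right module $\Tor_i^A(N^*,A/I)$ is finitely generated, as we see by resolving $N^*$. It is bounded as in Lemma~\ref{lemGrowth}, as we see by resolving $A/I$. By \eqref{eqDual},
\begin{equation}\label{eqExtO}
\Ext^i_A(A/I,N)\ \text{ lies in $\cO$ and is annihilated by $I$.}
\end{equation}

\subsection{}\label{secKL} Let $F$ be a finitely generated graded projective $A$-module and $N\in\cO$. Denote by $\Hom_A(F,N)^\mu$ the space of morphisms which send each $F_k$ into $N^{\mu+k}$, and set
$$\ch_FN=\sum_\mu\dim\Hom_A(F,N)^\mu\,e^{\mu\eps}.$$
Thus $\ch_AN=\ch N$. By additivity and finite projective resolutions, $\ch_\xi x$ is defined for all $x\in K$ and all $\xi$ in the real Grothendieck group $K^{\mathrm{gr}}$ of finitely generated graded $A$-modules. If $N$ is simple and graded by $N_k=N^{\mu+k}$, then for every finitely generated graded $U$
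\begin{equation}\label{eqchU}
\ch_UN=e^{\mu\eps}\sum_{i,k}(-1)^i\dim\Ext^i_A(U,N)_k\,e^{k\eps}.
\end{equation}

We filter $K$ by the growth of characters:
$$K_{<d}=\{x\in K\mid\lim\eps^d\ch_Fx=0\ \text{ for all }F\}.$$
Clearly $[L]$ lies in $K_{<d(L)+1}$ but not in $K_{<d(L)}$. Because of cancellation, $K_{<d}$ is in general larger than the span of the modules of dimension less than $d$.

By (A2), there is a unique $b(L)\in K$ with
\begin{equation}\label{eqb}
[L]-b(L)\in K_{<d(L)}\qquad\text{and}\qquad\chi\big(b(L),K_{<d(L)}\big)=0 .
\end{equation}
We define numbers $\kappa(L,L')$ by
$$b(L)=\sum_{L'}\kappa(L,L')\,[L'],$$
and write $L\KL L'$ if $\kappa(L,L')\neq0$. We call $\KL$ the {\em Kazhdan--Lusztig order}. That it is reflexive and transitive is part of Theorem~\ref{thmMain}.

\section{Harish-Chandra bimodules}\label{secHC}

We assume (A1) and (A2). We call a graded $A$-bimodule {\em admissible} if it is finitely generated as a right $A$-module and as a module over the algebra $S$ of \ref{secA}. These are the only properties of Harish-Chandra bimodules that we use.

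\begin{thm}\label{thmTor}
Let $B$ be an admissible bimodule and $P$ a projective object of $\cO$. Then $\Tor_i^A(B,P)=0$ for all $i>0$.
\end{thm}

The proof needs two lemmas. Set $R^+_r=A_{\ge0}/A_{\ge r}$ and $R^-_r=A_{\le0}/A_{\le-r}$ for $r>0$.

\begin{lemma}\label{lemAR}
Let $B$ be admissible and $i,r>0$. For some $r'\ge r$, the natural map
$$H_i\big(R^-_{r'}\Lot_{A_{\le0}}B\Lot_{A_{\ge0}}R^+_{r'}\big)\;\to\;H_i\big(R^-_{r}\Lot_{A_{\le0}}B\Lot_{A_{\ge0}}R^+_{r}\big)$$
is zero.
\end{lemma}
\begin{proof}
Grade $S$ by placing $A_{-j}\otimes A_k$ in degree $j+k$. The kernel $\fs_r$ of $S\to R^-_r\otimes R^+_r$ satisfies $S_{\ge2r}\subset\fs_r\subset S_{\ge r}$. Choose a resolution of $B$ by finitely generated free $S$-modules. Let $G$ be its term in homological degree $i-1$, and $\Omega\subset G$ the $i$-th syzygy. The target of our map is
$$\Tor_i^S(S/\fs_r,B)=(\Omega\cap\fs_rG)/\fs_r\Omega .$$
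The Rees ring $\bigoplus_{k\in\mZ}S_{\ge k}t^k$ is a polynomial ring in $t^{-1}$ over $\bigoplus_kS_kt^k\cong S$, so it is noetherian. Hence its module $\bigoplus_k(\Omega\cap S_{\ge k}G)t^k$ is finitely generated. This gives $c\ge0$ such that $\Omega\cap S_{\ge k}G\subset S_{\ge k-c}\,\Omega$ for all $k$. Now take $r'=2r+c$.
\end{proof}

\begin{lemma}\label{lemLift}
Let $P$ be an indecomposable projective object of $\cO$, and set $C_r=A\Lot_{A_{\ge0}}R^+_r$. For $r$ large and any $r'\ge r$, the identity of $P$ factors in the derived category of $A$-modules as
$$P\to C_{r'}\to C_r\to P,$$
where the middle arrow is the natural one.
\end{lemma}
\begin{proof}
Let $G_\bullet$ be a resolution of $R^+_r$ by finitely generated graded free $A_{\ge0}$-modules. For each $i$, the inclusion $G_i\subset A\otimes_{A_{\ge0}}G_i$ is an equality in all large degrees. So each $H_i(C_r)$ is finitely generated, graded and bounded above. It lies in $\cO$ by Lemma~\ref{lemGrowth}.

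The module $P$ has simple top, so it is generated by one vector. For $r$ large, $A_{\ge r}$ annihilates this vector. We get surjections $H_0(C_{r'})\to H_0(C_r)=A/AA_{\ge r}\to P$ in $\cO$, and their composite has a section. The obstruction to lifting the section to $C_{r'}$ lies in $\Hom(P,(\tau_{<0}C_{r'})[1])$. This group is zero, because $P$ has finite projective dimension over $A$ and $\Ext^j_A(P,N)=0$ for $j>0$ and $N\in\cO$.
\end{proof}

\subsection{Proof of Theorem~\ref{thmTor}} We may take $P$ indecomposable and graded. Set $D=B\Lot_AP$. The right module $B$ has a finite resolution by finitely generated graded projectives. Hence the homology of $D$ lives in degrees at most $c$, for some $c$.

Fix $i>0$ and a large $r$, and choose $r'$ as in Lemma~\ref{lemAR}. By Lemma~\ref{lemLift}, the natural morphism $D\to R^-_r\Lot_{A_{\le0}}D$ factors through
$$R^-_{r'}\Lot_{A_{\le0}}B\Lot_{A_{\ge0}}R^+_{r'}\;\to\;R^-_{r}\Lot_{A_{\le0}}B\Lot_{A_{\ge0}}R^+_{r}.$$
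It is therefore zero on $H_i$. Consequently $H_i(A_{\le-r}\Lot_{A_{\le0}}D)\to H_i(D)$ is surjective. This map preserves degrees, and its source lives in degrees at most $c-r$. Since $r$ can be arbitrarily large, $H_i(D)=0$.\qed

\begin{lemma}\label{lemAdm}
For ideals $I,J$ of $A$, all bimodules $\Ext^i_A(A/J,A/I)$ are admissible. In particular $A/I$ is admissible.
\end{lemma}
\begin{proof}
We write a tilde for the Rees construction with respect to the filtration, with variable $\hbar$. The bimodule $Y=\Ext^i_{\widetilde A}(\widetilde{A/J},\widetilde{A/I})$ is finitely generated as a right module, and it specialises to $\Ext^i_A(A/J,A/I)$ at $\hbar=1$. The quotient $Y/\hbar Y$ embeds into
$$\Ext^i_{\widetilde A}\big(\widetilde{A/J},\gr(A/I)\big)=\Ext^i_{\gr A}\big(\gr(A/J),\gr(A/I)\big).$$
The two actions of the central subalgebra $Z$ on this space agree, and make it a finitely generated $Z$-module. As $Z_{\le0}\otimes Z_{\ge0}\to Z$ is surjective, $Y/\hbar Y$ is finitely generated over $\gr S$. By Nakayama's lemma for the Rees grading, $Y$ is finitely generated over $\widetilde S$. Now set $\hbar=1$.
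\end{proof}

\begin{thm}\label{thmPure}
Let $I$ be a prime ideal of $A$ and $L'\in\cO$ a simple module.
\begin{enumerate}
\item We have $\Ext^i_A(A/I,E(L'))=0$ for $i>0$.
\item The module $\Hom_A(A/I,E(L'))$ is non-zero if and only if $IL'=0$. Each of its simple quotients has annihilator exactly $I$.
\end{enumerate}
\end{thm}
\begin{proof}
The first claim in (2) holds because $L'$ is the socle of $E(L')$. For the other claims we use the duality in \ref{secDual} and exchange $A$ with $A^{\op}$. We must then show, for $P$ projective in $\cO$, that $\Tor^A_i(A/I,P)=0$ for $i>0$ and that every simple submodule of $P/IP$ has annihilator $I$. The vanishing is Theorem~\ref{thmTor}.

Let $J$ be an ideal which strictly contains $I$. Take a finite resolution $F_\bullet$ of $A/J$ by finitely generated projective modules, and consider the bounded complex of right modules $C=\Hom_A(F_\bullet,A/I)$. Its terms are summands of finite sums of copies of $A/I$. By Lemma~\ref{lemAdm} and Theorem~\ref{thmTor}, both the terms and the cohomology of $C$ are acyclic for $-\otimes_AP$. By descending induction, so are its cocycles and coboundaries. Hence $H^0(C\otimes_AP)=H^0(C)\otimes_AP$, that is,
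$$\Hom_A(A/J,P/IP)\;\cong\;\Hom_A(A/J,A/I)\otimes_AP .$$
The right-hand side is zero since $I$ is prime. So $J$ annihilates no simple submodule of $P/IP$.
\end{proof}

\section{Goldie ranks}\label{secGoldie}

In this section we fix a simple $L\in\cO$. We set $I=\Ann L$ and $\bar A=A/I$, and let $Q$ be the simple artinian ring of fractions of $\bar A$. For a finitely generated right $A$-module $U$, the normalised Goldie rank is
$$\rk_IU=\frac{\mathrm{length}(U\otimes_AQ)}{\mathrm{length}(Q)} .$$

\begin{thm}\label{thmGoldie}
For every finitely generated graded projective module $F$,
$$\lim\frac{\ch_FL}{\ch L}=\rk_I\Hom_A(F,A).$$
In particular, this limit depends on $L$ only through its annihilator.
\end{thm}

\subsection{} Fix a grading on $L$. For a finitely generated graded right $\bar A$-module $U$, we set
$$\rho(U)=\limsup\frac{\sum_k\dim(U\otimes_{\bar A}L)_k\,e^{k\eps}}{\sum_k\dim L_k\,e^{k\eps}} .$$
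We have $\rho(\bar A)=1$. On a direct sum of $r$ shifts of $U$, the value of $\rho$ is $r\rho(U)$. An exact sequence $U'\to U\to U''\to0$ gives $\rho(U'')\le\rho(U)\le\rho(U')+\rho(U'')$.

\begin{lemma}\label{lemTors}
If $\rk_IU=0$, then $\rho(U)=0$.
\end{lemma}
\begin{proof}
Suppose that $\rho(U)>0$. As $U$ is noetherian, we may pass to a quotient and assume that $\rho$ vanishes on all proper graded quotients of $U$. The $\bar A$-module $U$ is faithful. Indeed, a non-zero ideal $J$ of $\bar A$ satisfies $JL=L$, so $UJ=0$ would force $U\otimes_{\bar A}L=0$.

We claim that for each $r\ge0$ there is a direct sum $U_r$ of $r$ shifts of $U$, and a homogeneous $x\in U_r$, with $\rho(U_r/x\bar A)=0$. This is trivial for $r=0$. Suppose that $U_r$ and $x$ are given. Since $\rk_IU_r=0$, the annihilator $\mathfrak a$ of $x$ is a non-zero graded right ideal. By faithfulness there is a homogeneous $y\in U$ with $y\mathfrak a\ne0$. Shift $U$ so that $x$ and $y$ have the same degree, and set $U_{r+1}=U_r\oplus U$. The exact sequence
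$$U/y\mathfrak a\;\to\;U_{r+1}/(x,y)\bar A\;\to\;U_r/x\bar A\;\to\;0$$
completes the induction.

The claim gives $r\rho(U)=\rho(U_r)\le\rho(x\bar A)\le1$ for all $r$, a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{thmGoldie}} We first show that $\rho(U)\le\rk_IU$ for all $U$. By the graded Goldie theorem \cite{GS}, inverting the homogeneous regular elements of the $\mZ$-graded prime noetherian ring $\bar A$ yields a graded simple, graded artinian ring $Q'\subset Q$. So every finitely generated graded right $Q'$-module is a direct sum of shifts of one graded simple module $V$. Write
$$Q'\cong\bigoplus_{j=1}^qV\langle k_j\rangle,$$
and suppose that $U\otimes_{\bar A}Q'$ is a sum of $l$ shifts of $V$. Then $\rk_IU=l/q$. The module $U'=\bigoplus_jU\langle k_j\rangle$ becomes graded free of rank $l$ over $Q'$. Clearing denominators, we find $l$ homogeneous elements of $U'$ such that the quotient by the submodule they generate has rank zero. Lemma~\ref{lemTors} then gives $q\rho(U)=\rho(U')\le l$, as required.

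Now take $U=\Hom_A(F,A)\otimes_A\bar A$, so that $U\otimes_{\bar A}L=\Hom_A(F,L)$. Choose $U''$ such that $U\oplus U''$ is graded free of finite rank. The ratios which define $\rho(U)$ and $\rho(U'')$ have a sum which tends to $\rk_IU+\rk_IU''$. Their upper limits are at most $\rk_IU$ and $\rk_IU''$. Hence they converge to these values.\qed

\section{The primitive spectrum}\label{secMain}

\subsection{} We can now prove that the Kazhdan--Lusztig order of \ref{secKL} is the inclusion order.

\begin{thm}\label{thmMain}
Assume {\rm(A1)}, {\rm(A2)} and {\rm(A3)}. For all simple $L,L'\in\cO$ we have $\kappa(L,L')\ge0$ and
$$\Ann L\subset\Ann L'\quad\Longleftrightarrow\quad L\KL L'.$$
\end{thm}

Fix $L$, and set $I=\Ann L$ and $d=d(L)$. By \eqref{eqStrict}, every module in $\cO$ which is annihilated by $I$ has dimension at most $d$. So we can define
$$\beta_I=\sum_{L'}m_d\big(\Hom_A(A/I,E(L'))\big)\,[L']\;\in\;K .$$
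The theorem follows from parts (1) and (3) of the next proposition.

\begin{prop}\label{propBeta}\
\begin{enumerate}
\item The coefficient of $[L']$ in $\beta_I$ is positive if $IL'=0$, and is zero otherwise.
\item We have $\chi(\beta_I,x)=\lim\eps^d\ch_{A/I}x$ for all $x\in K$.
\item The class $b(L)$ is a positive multiple of $\beta_I$.
\end{enumerate}
\end{prop}
\begin{proof}
By Theorem~\ref{thmPure}(2), the module $\Hom_A(A/I,E(L'))$ vanishes unless $IL'=0$. When $IL'=0$, it has a simple quotient with annihilator $I$. That quotient has dimension $d$ by \eqref{eqStrict}, which proves (1).

By \eqref{eqExtO}, \eqref{eqchU} and Lemma~\ref{lemGrowth}, we have
$$\lim\eps^d\ch_{A/I}N=\sum_i(-1)^i\,m_d\big(\Ext^i_A(A/I,N)\big)$$
for simple $N$. Both sides are additive, so this holds for all $N\in\cO$. For $N=E(L')$, only the term $i=0$ survives, by Theorem~\ref{thmPure}(1). This term is the coefficient of $[L']$ in $\beta_I$, which equals $\chi(\beta_I,E(L'))$. The classes of the $E(L')$ form a basis of $K$, so (2) follows.

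By (2), we have $\chi(\beta_I,K_{<d})=0$. Next, let $L'$ be annihilated by $I$, and let $F$ be finitely generated graded projective. Then
$$\lim\eps^d\ch_FL'=m_d(L')\cdot\rk_I\Hom_A(F,A).$$
If $\Ann L'=I$, this is Theorem~\ref{thmGoldie}. Otherwise both sides are zero by \eqref{eqStrict}. By (1), $\beta_I$ is a combination of such $L'$ and $m_d(\beta_I)>0$. It follows that
$$[L]-\frac{m(L)}{m_d(\beta_I)}\,\beta_I\;\in\;K_{<d}.$$
Thus $m(L)\beta_I/m_d(\beta_I)$ satisfies both conditions in \eqref{eqb}, which proves (3).
\end{proof}

We also obtain the analogue of Joseph's theorem on Goldie rank polynomials.

\begin{cor}\label{corJoseph}
The following are equivalent.
\begin{enumerate}
\item $\Ann L=\Ann L'$.
\item The classes $b(L)$ and $b(L')$ are proportional.
\item We have $d(L)=d(L')$, and $\lim\ch_FL/\ch L=\lim\ch_FL'/\ch L'$ for all $F$.
\end{enumerate}
\end{cor}
\begin{proof}
By \eqref{eqStrict} and Theorem~\ref{thmGoldie}, (1) implies (3). Under (3), the class $[L]/m(L)-[L']/m(L')$ lies in $K_{<d(L)}$, which gives (2). Finally, (2) implies (1) by Theorem~\ref{thmMain}.
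\end{proof}

\section{Symplectic resolutions}\label{secGeo}

\subsection{} Let $\pi:M\to X=\mathrm{Spec}\,\mC[M]$ be a conical symplectic resolution of dimension $2n$, as in \cite{BLPW}. Thus $M$ is smooth and symplectic, and $\pi$ is projective and birational. A group $\mS=\mC^\times$ contracts $X$ to a point and scales the symplectic form with positive weight. We fix a Hamiltonian action of $\mT=\mC^\times$ which commutes with $\mS$ and has finitely many fixed points.

A suitable cocharacter of $\mS\times\mT$ gives a Bia\l ynicki-Birula paving of $M$ by affine spaces. So $H^\bullet(M)$ is spanned by algebraic classes, where we always take real coefficients. In particular, $H^\bullet_\mT(M)$ is free over $H^\bullet_\mT(\mathrm{pt})=\mR[\eps]$, and restriction to the fixed points is injective. On $\sH=H^{2n}_\mT(M)$ we have the form
$$(\alpha,\alpha')=(-1)^n\sum_{p\in M^\mT}\frac{\alpha|_p\;\alpha'|_p}{e(T_pM)} ,$$
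with $e$ the equivariant Euler class. It is positive definite, since the weights on $T_pM$ come in opposite pairs. For $0\le d\le n$ we set
$$\sH_d=\eps^dH^{2n-2d}_\mT(M)\subset\sH .$$

\subsection{}\label{secKnown} Let $\cA$ be a filtered quantisation of $M$ and $A=\Gamma(M,\cA)$, so that $\gr A=\mC[X]$. Let $h\in A$ be a quantum moment map for $\mT$. We assume {\em abelian localisation}: the functor $\Loc=\cA\otimes_A-$ is an equivalence from finitely generated $A$-modules to coherent $\cA$-modules. This holds for any quantisation parameter after adding a large multiple of an ample class, see \cite[Section~5]{BPW}. We use the following known results.
\begin{enumerate}
\item The algebra $A$ has finite global dimension. Category $\cO$ is a highest weight category with simple objects indexed by $M^\mT$, and $\Ext^\bullet_\cO=\Ext^\bullet_A$ on $\cO$. See \cite[Section~5]{BLPW} and \cite[Sections~2 and~4]{Lo3}.
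\item For $N\in\cO$, the sheaf $\gr\Loc N$ is supported on the attracting locus $M^+$ of $\mT$, which is Lagrangian. Its $n$-dimensional cycle defines a class $\CC(N)\in\sH$, and $\chi(N,N')=(\CC(N),\CC(N'))$. See \cite[Section~6]{BLPW}.
\item A simple holonomic module $L$, in particular a simple object of $\cO$, satisfies $\GK A/\Ann L=2\GK L$. See \cite[Theorems~1.2 and~1.3]{Lo2}.
\item The map $\pi$ is semismall \cite{Ka1}, and $M$ has an $\mS$-equivariant vector bundle $\cE$ which is a tilting generator \cite[Theorems~1.4 and~1.8]{Ka2}.
\end{enumerate}
The set $X^\mT=\pi(M^\mT)$ is finite, so (A1) holds. Properties (1)--(3) give (A2) and (A3). As $\dim\sH\le|M^\mT|=\dim K$, the map $\CC:K\to\sH$ is a bijective isometry.

\begin{thm}\label{thmGeo}
Let $A$ be as in \ref{secKnown}.
\begin{enumerate}
\item Every primitive ideal of $A$ is the annihilator of a simple module in $\cO$.
\item Let $L\in\cO$ be simple. The largest $d$ for which $\CC(L)$ is not orthogonal to $\sH_d$ is $d(L)$. The orthogonal projection of $\CC(L)$ onto this $\sH_d$ is
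$$\sum_{L'}\kappa(L,L')\,\CC(L').$$
The coefficient of $\CC(L')$ is positive if $\Ann L\subset\Ann L'$, and is zero otherwise.
\end{enumerate}
\end{thm}

\subsection{} Let $U$ be a finitely generated graded $A$-module. A good filtration by graded subspaces induces one on $\Loc U$. The $\mT$-equivariant sheaf $\gr\Loc U$ is a quotient of $\pi^*\gr U$, and its class in equivariant $K$-theory is independent of the filtration. Its equivariant Chern character defines a linear map
$$\gamma:K^{\mathrm{gr}}\to\widehat H:=\prod_{j\ge0}H^{2j}_\mT(M).$$
Suppose that $\gr\Loc U$ is supported in codimension at least $a$. Then $\gamma(U)$ has no terms of degree less than $2a$, and its term of degree $2a$ is the class of the codimension $a$ cycle of $\gr\Loc U$.

\begin{lemma}\label{lemIndex}
Let $0\le d\le n$ and $\xi\in K^{\mathrm{gr}}$. Suppose that $\gamma(\xi)$ is the sum of $\alpha\in H^{2n-2d}_\mT(M)$ and terms of higher degree. Then
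$$\lim\eps^d\ch_\xi x=\big((-\eps)^d\alpha,\CC(x)\big)\qquad\text{for all }x\in K.$$
\end{lemma}
\begin{proof}
We may take $x=[N]$, with $N$ simple and graded by $N_k=N^{\mu+k}$. Let $U$ be finitely generated and graded. The good filtrations give the standard $\mT$-equivariant spectral sequence from $\Ext^\bullet_{M}(\gr\Loc U,\gr\Loc N)$ to
$$\Ext^\bullet_{\cA}(\Loc U,\Loc N)=\Ext^\bullet_A(U,N).$$
Its first page is a finitely generated $\mC[X]$-module supported on $\pi(M^+)$, so each $\mT$-weight space of that page is finite dimensional. The two sides therefore have the same Euler characteristic in each weight. By \eqref{eqchU} and the localisation theorem in equivariant $K$-theory,
$$\ch_UN=e^{\mu\eps}\sum_{p\in M^\mT}\frac{\gamma(U)^\vee|_p\;\gamma(N)|_p}{\prod_w(1-e^{-w\eps})}.$$
Here $w$ runs over the $2n$ weights on $T_pM$, and $\vee$ multiplies $H^{2j}_\mT(M)$ by $(-1)^j$. By linearity the formula holds with $\xi$ in place of $U$. The lowest terms of $\gamma(\xi)^\vee$, of $\gamma(N)$ and of the denominator are $(-1)^{n-d}\alpha$, $\CC(N)$ and $e(T_pM)$. Multiplying by $\eps^d$ and taking the limit proves the lemma.
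\end{proof}

\begin{lemma}\label{lemSurj}
For every $\alpha\in H^{2a}_\mT(M)$ there is $\xi\in K^{\mathrm{gr}}$ such that $\gamma(\xi)$ is the sum of $\alpha$ and terms of higher degree.
\end{lemma}
\begin{proof}
Let $R$ be any $\mZ$-graded noetherian ring whose finitely generated modules have finite projective dimension. We first check that $K_0(R)$ is spanned by graded projective modules. Let $N$ be a finitely generated module. The graded ring $R[u]$, with $u$ of degree $1$, acts on $N[u^{\pm1}]$, where $y\in R_k$ sends $vu^j$ to $(yv)u^{j+k}$. Let $N'$ be the submodule generated by a finite generating set of $N$. Both $u$ and $u-1$ act injectively on $N'$. We have $N'/(u-1)N'\cong N$, while $N'/uN'$ is graded. These two modules have the same class, by Grothendieck's theorem $K_0(R[u])=K_0(R)$. A graded projective resolution of $N'/uN'$ proves the assertion.

Apply this to the endomorphism ring of the tilting bundle $\cE$, graded by $\mS$. We find that $K_0(M)$ is spanned by $\mS$-equivariant summands $\mathcal V$ of sums of twists of $\cE$. These satisfy $\Ext^2(\mathcal V,\mathcal V)=0$. So they deform order by order, and $\mS$-equivariantly, to coherent $\cA$-modules with associated graded $\mathcal V$. By abelian localisation, $\gr\Loc:K_0(A)\to K_0(M)$ is therefore surjective.

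Now apply the first paragraph to $A$. Since $H^\bullet(M)$ is spanned by Chern characters, the image of $\gamma$ surjects onto $H^\bullet(M)=\widehat H/\eps\widehat H$. Grading shifts show that this image is stable under multiplication by $e^\eps-1$. By induction it surjects onto $\widehat H/\eps^{k}\widehat H$ for all $k$. Take $k=a+1$.
\end{proof}

\subsection{Proof of Theorem~\ref{thmGeo}} We begin with (2). Set $I=\Ann L$ and $d=d(L)$. By (A3), the support of $\gr(A/I)$ has dimension $2d$. Since $\pi$ is semismall, its preimage has codimension at least $n-d$. So Lemma~\ref{lemIndex} applies to $\xi=[A/I]$. Comparing with Proposition~\ref{propBeta}(2), we obtain $\CC(\beta_I)=(-\eps)^d\alpha$ for some $\alpha\in H^{2n-2d}_\mT(M)$. Hence $\CC(b(L))\in\sH_d$ by Proposition~\ref{propBeta}(3).

Lemmas~\ref{lemIndex} and~\ref{lemSurj} show that $\CC(K_{<j})$ is orthogonal to $\sH_j$ for every $j$. As $[L]-b(L)\in K_{<d}$, the projection of $\CC(L)$ onto $\sH_d$ is $\CC(b(L))$, which is non-zero. For $j>d$ we have $[L]\in K_{<j}$, so the projection onto $\sH_j$ is zero. Now (2) follows from Theorem~\ref{thmMain}.

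For (1), let $I$ be primitive. By Theorem~\ref{thmPure}(2), it suffices to show that $I$ annihilates some simple module in $\cO$. Suppose that it does not. Then $\ch_{A/I}x=0$ for all $x\in K$, by \eqref{eqExtO} and \eqref{eqchU}. The module $\Loc(A/I)=\cA/\cA I$ is non-zero, and its support is coisotropic by Gabber's theorem \cite{Ga}. Let $a\le n$ be the codimension of the support, and $\alpha\in H_\mT^{2a}(M)$ the class of the corresponding effective cycle. Lemma~\ref{lemIndex} shows that $\eps^{n-a}\alpha$ is orthogonal to $\sH$, so $\alpha=0$.

Let $Y$ be any component of this cycle, and $y$ a general point of $Y$. Since $[A,\cA I]\subset\cA I$, the Hamiltonian vector fields of functions on $X$ preserve the ideal $\gr(\cA I)$. They are thus tangent to $Y$, which means that $(T_yY)^\perp\subset\ker d\pi$. Also $(T_yY)^\perp\subset T_yY$. So the general fibre of $Y\to\pi(Y)$ has dimension at least $a$, and exactly $a$ by semismallness. In particular, all the images $\pi(Y)$ have codimension $2a$.

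Take a transversal slice at a general point $z$ of one of these images. Over the slice, our cycle restricts to a non-zero combination of $a$-dimensional components of $\pi^{-1}(z)$. For a semismall resolution, the intersection form on the span of these components is non-degenerate, by the decomposition theorem, see \cite[Section~3]{dCM}. So $\alpha$ pairs non-trivially with one of them. This contradicts $\alpha=0$.\qed

\begin{rem}
Let $\Delta_p$ be the standard module at $p\in M^\mT$. By \cite[Section~6]{BLPW}, the class $\CC(\Delta_p)$ restricts at $p$ to the Euler class of the repelling half of $T_pM$, and it restricts to zero at all other fixed points. Theorem~\ref{thmGeo} thus computes the primitive spectrum by linear algebra from the matrix $[\Delta_p:L]$, the tangent weights and the image of $H^\bullet_\mT(M)$ in $H^\bullet_\mT(M^\mT)$. Only the matrix depends on the quantisation.
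\end{rem}

\section{Rational Cherednik algebras}\label{secCher}

\subsection{} Let $W\subset GL(\fh)$ be a complex reflection group. Let $H_c$ be its rational Cherednik algebra at $t=1$ and an arbitrary parameter $c$, see \cite{GGOR}. The standard modules $\Delta(\tau)=\mC[\fh]\otimes\tau$ and their simple quotients $L(\tau)$ are indexed by the irreducible representations of $W$, which we identify with their characters. By \cite[Corollary~6.6]{Gi}, every primitive ideal of $H_c$ has the form $J(\tau)=\Ann L(\tau)$.

We extend $\tau\mapsto[\Delta(\tau)]$ linearly, and so identify $K$ with the real span of the irreducible characters. We define class functions $x_\tau$ and $p_\tau$ by
$$[L(\tau)]=[\Delta(x_\tau)],\qquad p_\tau=\sum_\sigma\,[\Delta(\sigma):L(\tau)]\;\sigma .$$
Both are read off from the decomposition matrix. We write $f(w)=\dim\fh^w$ for the dimension of the fixed space of $w$, and set $d_\tau=\max\{f(w)\mid x_\tau(w)\ne0\}$.

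\begin{thm}\label{thmCher}
For all irreducible $\tau$ and $\sigma$, the number
$$\frac1{|W|}\sum_{w\in W,\ f(w)=d_\tau}x_\tau(w)\,p_\sigma(w^{-1})$$
is positive if $J(\tau)\subset J(\sigma)$, and is zero otherwise. Moreover, $J(\tau)=J(\sigma)$ if and only if $d_\tau=d_\sigma$ and the functions $x_\tau$ and $x_\sigma$ are proportional on $\{w\mid f(w)=d_\tau\}$.
\end{thm}

\begin{lemma}\label{lemCher}
Let $h$ be the negative of the Euler element. The pair $(H_c,h)$ satisfies {\rm(A1)--(A3)}, and $\chi$ is the usual inner product of characters. Furthermore,
$$K_{<d}=\{x\in K\mid x(w)=0\text{ whenever }f(w)\ge d\}.$$
\end{lemma}
\begin{proof}
We have $\gr H_c=\mC[\fh\oplus\fh^*]\rtimes W$, so (A1) holds with $Z=\mC[\fh\oplus\fh^*]^W$. Lifting minimal resolutions over $\gr H_c$ shows that $H_c$ has finite global dimension. It also shows that every finitely generated graded module has a finite resolution by sums of shifts of the projective modules $F_\sigma=H_c\otimes_W\sigma$.

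By \cite{GGOR}, $\cO$ is a highest weight category, and its costandard modules satisfy $[\nabla(\sigma)]=[\Delta(\sigma)]$. The module $\nabla(\sigma)$ is the graded dual of a free $\mathrm{Sym}(\fh)$-module. Hence
$$\Ext^i_{H_c}(\Delta(\tau),\nabla(\sigma))=\Ext^i_{\mathrm{Sym}(\fh)\rtimes W}(\tau,\nabla(\sigma))=0\qquad\text{for }i>0 .$$
So there are no higher extensions over $H_c$ from projective to injective objects of $\cO$. Finite injective resolutions in $\cO$ then give $\Ext_{H_c}^i(P,N)=0$ for $i>0$, $P$ projective in $\cO$ and $N\in\cO$. Thus $\Ext^\bullet_\cO=\Ext^\bullet_{H_c}$. The classes $[\Delta(\tau)]$ are orthonormal, and (A2) follows. Modules in $\cO$ are holonomic, so (A3) holds by \cite[Theorems~1.2 and~1.3]{Lo2}.

In the definition of $K_{<d}$ it suffices to use the modules $F_\sigma$. Equivalently, we may use the traces of the operators $we^{\eps h}$ for $w\in W$. The element $h$ acts on $\tau\subset\Delta(\tau)$ through a central element $z\in\mC W$, which is a linear combination of the identity and reflections. The trace of $we^{\eps h}$ on $\Delta(x)$ is therefore
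$$\frac{x(we^{\eps z})}{\det_{\fh^*}(1-e^{-\eps}w)} .$$
The denominator vanishes to order $f(w)$ at $\eps=0$. So $x\in K_{<d}$ forces $x(w)=0$ when $f(w)\ge d$.

Conversely, suppose that $x$ vanishes on all such elements. Multiplication by a reflection changes $f$ by at most one. Hence $x(wz^j)=0$ for $0\le j\le f(w)-d$. This shows that $\eps^d$ times the above trace tends to zero for every $w$.
\end{proof}

\subsection{Proof of Theorem~\ref{thmCher}} By Lemma~\ref{lemCher} we have $d(L(\tau))=d_\tau$. The same lemma shows that $b(L(\tau))$ is the class function which equals $x_\tau$ on $\{w\mid f(w)=d_\tau\}$ and is zero elsewhere. The coefficient of $[L(\sigma)]$ in $[\Delta(x)]$ is the inner product of $x$ with $p_\sigma$. So the number in the theorem is $\kappa(L(\tau),L(\sigma))$. We conclude by Theorem~\ref{thmMain} and Corollary~\ref{corJoseph}.\qed

\begin{rem}
Let $e\in\mC W$ be the averaging idempotent. The map $J\mapsto eJe$ identifies the poset of primitive ideals of $H_c$ which do not contain $e$ with the primitive spectrum of $eH_ce$. So the theorem also determines the primitive spectrum of the spherical subalgebra. This includes the parameters at which that algebra has infinite global dimension.
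\end{rem}

\subsection{} We end with an example. Take $W$ of type $B_2$ and $c=1/2$. Let $\tau_1,\tau_2$ be the linear characters other than $\mathrm{triv}$ and $\mathrm{sgn}$. By \cite{Ch}, the modules $\Delta(\fh)$ and $\Delta(\mathrm{sgn})$ are simple, and
$$x_{\tau_i}=\tau_i-\mathrm{sgn},\qquad x_{\mathrm{triv}}=\mathrm{triv}-\tau_1-\tau_2+\mathrm{sgn}.$$
The function $x_{\tau_1}$ takes the value $2$ on one class of reflections and $-2$ on the rotations of order four, and vanishes elsewhere. Discarding the rotations gives
$$b(L(\tau_1))=\tfrac12\big[\Delta(\mathrm{triv}+\tau_1-\tau_2-\mathrm{sgn})\big]=[L(\tau_1)]+\tfrac12[L(\mathrm{triv})],$$
and symmetrically for $\tau_2$. For $L(\fh)$ and $L(\mathrm{sgn})$ we get multiples of the regular character, in which every simple module occurs. So there are four primitive ideals. The smallest is $J(\fh)=J(\mathrm{sgn})$ and the largest is $J(\mathrm{triv})$, while $J(\tau_1)$ and $J(\tau_2)$ are incomparable.

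\end{document}
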